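\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cpol}{\mathfrak{c}^{\mathrm{pol}}}
\newcommand{\ccone}{\mathfrak{c}^{\mathrm{cone}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Unimodular covers of dilated lattice polytopes]{Unimodular covers of lattice $d$-polytopes dilated by a factor of at least $2d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 52B20; Secondary 11H06, 52C07, 14M25.}
\keywords{Lattice polytope, unimodular cover, dilation, rational cone, zonotope, lattice projection.}

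\begin{document}

\begin{abstract}
A \emph{unimodular cover} of a lattice $d$-polytope $P$ is a family of unimodular $d$-simplices whose union is $P$. All lattice polygons have one, but in higher dimension it may be necessary to dilate $P$ first.

Bruns and Gubeladze (2002) showed that all dilation factors beyond a threshold depending only on $d$ will do. The threshold was known to lie between $d-1$ and $O(d^6)$. We prove that its order of growth is linear:

- Every rational $d$-cone is covered by unimodular cones generated by vectors at most $2d-1$ times as long as the original generators.

- Every lattice $d$-simplex with edges of lattice length at least $2d$ has a unimodular cover. Hence so does $cP$, for every lattice $d$-polytope $P$ and every integer $c\ge 2d$.

Both bounds are optimal up to a factor that tends to two. We also obtain unimodular covers for all lattice zonotopes with edges of length at least $8$, regardless of the dimension, and for all lattice $d$-polytopes with edges of length at least $2d^2(d+1)$.
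\end{abstract}

\maketitle

\section{Introduction}

A \emph{lattice $d$-polytope} is a $d$-dimensional polytope with vertices in $\Z^d$. The smallest ones are the \emph{unimodular simplices}, whose edge v ectors at a vertex are a basis of $\Z^d$. A \emph{unimodular cover} of a polytope $P$ is a family of unimodular $d$-simplices, possibly overlapping, with union $P$. By Pick's Theorem every lattice polygon has one. From dimension three on there are simplices of arbitrarily large volume whose only lattice points are the vertices, and these have none. Dilation removes the obstruction, with a factor that does not depend on the polytope:

\begin{theorem}[Bruns and Gubeladze 2002~\cite{BG02}]
For each $d$ there is a positive integer $c_0$ such that $cP$ has a unimodular cover for every lattice $d$-polytope $P$ and every integer $c\ge c_0$.
\end{theorem}

We write $\cpol_d$ for the least such $c_0$. There is a companion constant for cones. If $C\subset\R^d$ is a pointed rational $d$-cone, let $\Delta_C$ be the convex hull of the origin and the primitive generators of the extreme rays of $C$. A cone is \emph{unimodular} if it is generated by a lattice basis. Then $\ccone_d$ is the infimum of the numbers $c$ such that every $C$ is a union of unimodular cones with generators in $c\Delta_C$.

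Here are two reasons to care about these constants:
\begin{itemize}
\item If $P$ has a unimodular cover then it is \emph{integrally closed}: each lattice point of $nP$ is a sum of $n$ lattice points of $P$. Moreover, at most $d+1$ distinct summands are needed. This is the integer Carath\'eodory property studied in integer programming~\cite{Sebo}. Having a unimodular cover is strictly stronger than being integrally closed~\cite{BG99}.

\item A simplicial cone $C$ defines an abelian quotient singularity, and a primitive vector $b\in C$ defines a divisor over it. The log discrepancy of this divisor is the least $c$ with $b\in c\Delta_C$. Thus $\ccone_d$ controls the discrepancies needed to uniformize every toric valuation on a smooth toric chart.
\end{itemize}

Previous work on them can be summarized as follows.

\begin{theorem}[Known bounds]
\label{thm:known}
\
\begin{enumerate}
\item $cP$ is integrally closed for every $c\ge d-1$, and this fails in general for smaller $c$~\cite{BGT,EW}. In particular, $\cpol_d\ge d-1$.
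\item $\cpol_2=1$ and $\cpol_3=2$~\cite{KS,SZ}.
\item $\cpol_d$ and $\ccone_d$ are finite, with superexponential upper bounds~\cite{BG02}.
\item $\cpol_d=O(d^6)$, and $\ccone_d$ is polynomially bounded too. See von Thaden~\cite{vT}, \cite[Chapter~3]{BG09}, and the account in~\cite{BvT}.
\end{enumerate}
\end{theorem}

This leaves the order of growth undetermined. Our main result is that it is linear.

\begin{theorem}
\label{thm:main}
For every $d\ge2$,
\[
d-1\le \ccone_d\le 2d-1
\qquad\text{and}\qquad
d-1\le \cpol_d\le 2d .
\]
\end{theorem}

We do not determine the exact values. In particular, we do not know whether $\cpol_d=d-1$ holds beyond dimension three.

The bound for cones is proved in Section~\ref{sec:cones}. The one for polytopes follows from a stronger statement, proved in Section~\ref{sec:simplices}. In it, the \emph{lattice length} of an edge is its number of lattice points minus one.

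\begin{theorem}
\label{thm:simplex}
Every lattice $d$-simplex whose edges have lattice length at least $2d$ has a unimodular cover.
\end{theorem}

Section~\ref{sec:edges} deals with other polytopes that have long edges but need not be dilations:

\begin{theorem}
\label{thm:edges}
A lattice $d$-polytope $P$ has a unimodular cover in each of the following cases:
\begin{enumerate}
\item $P$ is a zonotope and its edges have lattice length at least $8$.
\item The edges of $P$ have lattice length at least $2d^2(d+1)$.
\end{enumerate}
\end{theorem}

For comparison, Gubeladze~\cite{Gub} proved that edges of length at least $4d(d+1)$ make a lattice polytope integrally closed, and that $d(d+1)$ is enough for simplices. Haase and Hofmann~\cite{HH} halved the first number. Codenotti and Santos~\cite{CS} showed that all three-dimensional lattice parallelepipeds have unimodular covers, and raised the question for higher dimensions. Part~(1) gives such a cover in every dimension after dilating by an absolute constant, but says nothing about the undilated case.

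Our method resembles the proof of the volume bound for hollow $4$-simplices of Iglesias-Vali\~no and Santos~\cite[Section~3]{IVS}. They project a simplex along its longest rational segment, work in the image, and return using the fact that a long fiber over a lattice point must meet the lattice. For them this fact forces fibers to be short; we use it to produce lattice points. We also let the direction of projection depend on the point $x$ to be covered. Writing $x$ in the coordinates given by the edges at a vertex, we project away the largest coordinate, cover the image of $x$ by induction, and lift. Two situations arise:

\begin{itemize}
\item If the coordinate is at least one, there is room in the fibers to round every vertex to a lattice point and still capture $x$ (Lemma~\ref{lemma:chimney}).

\item If it is smaller, the roundings may push the lifted simplex above $x$. The total error is bounded by the sum of the coefficients of the projected point in the current basis, and that sum is small if the basis vectors are \emph{long}. So we lengthen them on purpose, adding short ones to each other until at most one is left (Lemma~\ref{lemma:lengthen}). The last short vector spans a plane with the direction of projection, and in that plane Pick's Theorem finishes the job (Lemma~\ref{lemma:lift}).
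\end{itemize}

The individual moves are classical. They are the subtractive step of multidimensional continued fractions, the Hirzebruch--Jung subdivision of a plane cone, and the staircase triangulation of a prism over a unimodular simplex, as used in~\cite{DHZ} and~\cite[Section~2]{HPPS}. What is new is the way they are combined.

\section{Unimodular cones with short generators}
\label{sec:cones}

Here we prove the upper bound on $\ccone_d$ (Theorem~\ref{thm:cone}), together with a variant that bounds each coordinate separately (Proposition~\ref{prop:cube}).

\subsection{Tools for changing and lifting bases}

It is convenient to fix the cone and vary the lattice. From now on $\cL$ is a lattice with $\Z^d\subset\cL\subset\R^d$, and unimodularity refers to $\cL$. Note that $\cL\subset\frac1D\Z^d$, where $D$ is the index of $\Z^d$ in $\cL$.

Let $y^{(k)}\in\R^k$ denote the first $k$ coordinates of $y$, and let $\cL_k:=\{b^{(k)}:b\in\cL\}$. This is a lattice containing $\Z^k$. The kernel of the projection $\cL_{k+1}\to\cL_k$ is generated by a vector $\delta e_{k+1}$, where $1/\delta$ is a positive integer depending on $k$. Consequently:
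\begin{itemize}
\item Each $b\in\cL_k$ has a \emph{lowest lift} $\tilde b=(b,h)\in\cL_{k+1}$, with $0\le h<\delta\le1$.
\item The lowest lifts of a basis of $\cL_k$, together with $\delta e_{k+1}$, are a basis of $\cL_{k+1}$.
\end{itemize}
We write $|b|$ for the sum of the coordinates of a nonnegative vector $b$.

\begin{definition}
A \emph{frame} for $y\in\R^k_{\ge0}$ is a basis $b_1,\dots,b_k$ of $\cL_k$, contained in $\R^k_{\ge0}$, such that $y=\sum\lambda_ib_i$ with all $\lambda_i\ge0$. We call $\lambda_i$ the \emph{weight} of $b_i$.

A \emph{stretched frame} is a frame with a distinguished vector, say $b_1$, and a positive integer $m$. Its \emph{corners} are $mb_1,b_2,\dots,b_k$. Its \emph{load} is the sum of the coefficients of $y$ with respect to the corners, that is,
\[
\frac{\lambda_1}m+\lambda_2+\dots+\lambda_k .
\]
\end{definition}

We change frames in two ways. The first is to \emph{merge} two vectors $b_i$ and $b_j$, labeled so that $\lambda_i\le\lambda_j$. This means replacing $b_i$ with $b_i+b_j$. The result is again a frame for $y$, since
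\[
\lambda_ib_i+\lambda_jb_j=\lambda_i(b_i+b_j)+(\lambda_j-\lambda_i)b_j .
\]
The second distributes one basis vector among all the others:

\begin{lemma}
\label{lemma:split}
Let $u,b_1,\dots,b_k$ be a basis of a lattice and let $\lambda_1,\dots,\lambda_k\ge0$. Let $n_1,\dots,n_k$ be nonnegative integers, not all zero, and let $0\le t\le\sum\lambda_in_i$.

Then the lattice has a basis consisting of vectors of the form $b_i+nu$, with $0\le n\le n_i$, in which the coefficients of $\sum\lambda_ib_i+tu$ are nonnegative and add up to $\sum\lambda_i$.
\end{lemma}

\begin{proof}
Go from $(0,\dots,0)$ to $(n_1,\dots,n_k)$ increasing one entry by one unit at a time. There is a step, say the one that increases the $j$-th entry of $(\nu_1,\dots,\nu_k)$, for which $t=\sum\lambda_i\nu_i+s$ with $0\le s\le\lambda_j$. Take the vectors $b_i+\nu_iu$, for $i=1,\dots,k$, together with $b_j+(\nu_j+1)u$. They form a basis. The two vectors coming from $b_j$ get coefficients $\lambda_j-s$ and $s$, and the others get $\lambda_i$.
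\end{proof}

The next two lemmas explain why we want the load to be small.

\begin{lemma}
\label{lemma:load_one}
If $y\in\R^k_{\ge0}$ has a stretched frame of load at most one, then $y$ lies in a unimodular simplex contained in the convex hull of the origin and the corners.
\end{lemma}

\begin{proof}
The hypothesis says that $y\in\conv(0,mb_1,b_2,\dots,b_k)$. This simplex is the union of the unimodular simplices $\conv(jb_1,(j+1)b_1,b_2,\dots,b_k)$, for $j=0,\dots,m-1$.
\end{proof}

\begin{lemma}
\label{lemma:lift}
Let $y\in\R^{k+1}_{\ge0}$. Suppose that $y^{(k)}$ has a stretched frame with corners $mb_1,b_2,\dots,b_k$ and load at most $y_{k+1}$. Let $p$ be the lowest lift of $mb_1$.

Then $y$ has a frame consisting of $\tilde b_2,\dots,\tilde b_k$, with the same weights as $b_2,\dots,b_k$, and two vectors in the triangle $\conv(0,p,e_{k+1})$.
\end{lemma}

Observe that $p$ is in general not equal to $m\tilde b_1$. Stretching $b_1$ before lifting it is what keeps the last coordinate of $p$ below one.

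\begin{proof}
For some $\beta\in\R$ we have
\[
z:=y-\sum_{i\ge2}\lambda_i\tilde b_i=\frac{\lambda_1}m\,p+\beta e_{k+1}.
\]
Lowest lifts have last coordinate less than one, so $\beta$ is at least $y_{k+1}$ minus the load. Hence $\beta\ge0$, and $z$ lies in the cone spanned by $p$ and $e_{k+1}$.

Let $E$ be the plane spanned by these two vectors. Triangulate $\conv(0,p,e_{k+1})$ using all its lattice points. By Pick's Theorem the triangles are unimodular for $E\cap\cL_{k+1}$, and those incident to the origin cover a neighborhood of the origin in the cone. So $z$ is a nonnegative combination of a basis $b',b''$ of $E\cap\cL_{k+1}$ contained in $\conv(0,p,e_{k+1})$.

Finally, $\delta e_{k+1},\tilde b_1,\tilde b_2,\dots,\tilde b_k$ is a basis of $\cL_{k+1}$ whose first two vectors are a basis of $E\cap\cL_{k+1}$. It remains a basis when we replace these two with $b'$ and $b''$.
\end{proof}

\subsection{Bounding the sum of the coordinates}

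\begin{lemma}
\label{lemma:lengthen}
Suppose that $y\in\R^k_{\ge0}$ has a frame with $|b_i|<2k$ for all $i$. Then it has a stretched frame in which every corner $v$ satisfies $k\le|v|<2k$. Its load is at most $\max_jy_j$.
\end{lemma}

\begin{proof}
Call a vector $b$ \emph{short} if $|b|<k$. As long as the frame has two short vectors, merge them. This preserves the inequalities $|b_i|<2k$ and increases $\sum|b_i|$ by at least $1/D$, so the process stops.

If no short vector is left, take $m=1$. Otherwise let $b_1$ be the only one and let $m:=\lceil k/|b_1|\rceil$. Then $k\le m|b_1|<k+|b_1|<2k$.

Since $|\cdot|$ is linear on $\R^k_{\ge0}$ and at least $k$ on each corner, the load is at most $|y|/k\le\max_jy_j$.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}
\label{thm:cone}
Every $y\in\R^d_{\ge0}$ has a frame with $|b_i|\le2d-1$ for all $i$. As a consequence, $\ccone_d\le2d-1$.
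\end{theorem}

\begin{proof}
Order the coordinates so that $y_1\le\dots\le y_d$. We show by induction that $y^{(k)}$ has a frame with $|b_i|\le2k-1$. For $k=1$ take the positive generator of $\cL_1$.

Given such a frame for $y^{(k)}$, with $k<d$, Lemma~\ref{lemma:lengthen} produces a stretched frame with load at most $y_k\le y_{k+1}$ and with $|v|<2k$ for each corner $v$. The lowest lifts of the corners have coordinate sum less than $2k+1$. Hence so do all the vectors in the frame for $y^{(k+1)}$ given by Lemma~\ref{lemma:lift}.

Now let $C$ be a pointed rational $d$-cone. By Carath\'eodory's Theorem, $C$ is a union of simplicial $d$-cones $C'$ spanned by extreme rays of $C$, and these have $\Delta_{C'}\subset\Delta_C$. Taking the primitive generators of $C'$ as coordinate vectors turns $C'$ into $\R^d_{\ge0}$, the lattice into some $\cL\supset\Z^d$, and $c\Delta_{C'}$ into $\{b\ge0:|b|\le c\}$. So the first part applies.
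\end{proof}

Applying Lemmas~\ref{lemma:lengthen} and~\ref{lemma:load_one} to the frame of Theorem~\ref{thm:cone} gives an affine version:

\begin{corollary}
\label{coro:corner}
Every $y\in[0,1]^d$ lies in a unimodular simplex contained in $\{v\in\R^d_{\ge0}:|v|\le2d\}$. \qed
\end{corollary}

\subsection{Bounding each coordinate}

The following variant of Corollary~\ref{coro:corner} is needed only for zonotopes. Its proof takes more care over which vectors are merged, so that no single coordinate can build up.

\begin{proposition}
\label{prop:cube}
Every $y\in[0,1]^d$ lies in a unimodular simplex contained in $[0,8]^d$.
\end{proposition}

\begin{proof}
There are finitely many unimodular simplices in $[0,8]^d$, so their union is closed. We may therefore assume $0<y_1\le\dots\le y_d$. Put $y_{d+1}:=1$.

For $k=1,\dots,d$ we construct a frame for $y^{(k)}$ and an index $s\in\{0,\dots,k\}$. At most two vectors of the frame are labeled \emph{active} and the rest \emph{passive}. Writing $W$ for the total weight of the passive vectors, we require:
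\begin{enumerate}
\item[(a)] Active vectors vanish in the first $s$ coordinates.
\item[(b)] In every vector of the frame, the first $s$ coordinates are at most $8$ and the others are at most $4$.
\item[(c)] If there is an active vector then $W\le y_k/2$. Otherwise $W\le y_k$ and $s=k$.
\end{enumerate}
For $k=1$ take $s=0$ and let the positive generator of $\cL_1$ be active. Suppose now that the data are given for some $k\le d$, and let $Y:=y_{k+1}$. We use several times that if $b$ has weight $\lambda$ then all coordinates of $\lambda b$ are at most $Y$.

\smallskip\noindent\emph{Preparation.}
If there are two active vectors, merge them repeatedly while both have weight greater than $Y/2$. Each merge lowers the total weight by more than $Y/2$, so this stops. Each vector created has weight greater than $Y/2$, hence coordinates less than $2$. Then relabel as passive one of the two, choosing it with weight at most $Y/2$. In all cases we now have at most one active vector, (a) and (b) still hold, and $W\le Y$.

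If there is an active vector $b$, of weight $\lambda$, put $m:=\max\{1,\lceil2\lambda/Y\rceil\}$. Then
\begin{equation}
\label{eq:active}
\lambda/m\le Y/2
\qquad\text{and}\qquad
mb\in\{0\}^s\times[0,4]^{k-s}.
\end{equation}
Indeed, for $m=1$ the second claim follows from (a) and (b). For $m\ge2$ it follows from (a) and $m<4\lambda/Y$.

\smallskip\noindent\emph{Case 1: $W\le Y/2$.}
Stretch the active vector by $m$, if there is one. We get a stretched frame with load at most $Y$ and corners in $[0,8]^k$. If $k=d$, Lemma~\ref{lemma:load_one} finishes the proof.

If $k<d$ and there is an active vector, apply Lemma~\ref{lemma:lift} and let the two vectors in the triangle be the active ones. If there is none, take the lowest lifts of the whole frame and add $\delta e_{k+1}$ as an active vector; its weight is nonnegative because $W\le Y$. Either way $W$ is unchanged, and (a)--(c) hold for $k+1$ with the same $s$, by~\eqref{eq:active}.

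\smallskip\noindent\emph{Case 2: $Y/2<W\le Y$.}
If there is an active vector $b$, distribute it among the passive ones using Lemma~\ref{lemma:split} with $u=b$, $t=\lambda$ and all $n_i=m$. This is allowed since $\lambda\le mY/2\le mW$. By~\eqref{eq:active}, the first $s$ coordinates of the passive vectors do not change, and the others increase by at most $4$. So, with or without an active vector, we obtain a frame $b_1,\dots,b_k\in[0,8]^k$ whose weights $\lambda_i$ add up to $W$. If $k=d$, Lemma~\ref{lemma:load_one} finishes the proof.

If $k<d$, let $\tilde b_i=(b_i,h_i)$ be the lowest lifts. Then
\[
y^{(k+1)}=\sum\lambda_i\tilde b_i+t\,\delta e_{k+1},
\qquad\text{where}\quad
0\le t=\frac{Y-\sum\lambda_ih_i}{\delta}\le\frac{2W}\delta .
\]
Lemma~\ref{lemma:split}, with $u=\delta e_{k+1}$ and all $n_i=2/\delta$, gives a frame for $y^{(k+1)}$ of total weight $W$ contained in $[0,8]^k\times[0,3]$. Declare all its vectors passive and set $s=k+1$.
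\end{proof}

\section{Unimodular covers of simplices with long edges}
\label{sec:simplices}

This section proves Theorems~\ref{thm:simplex} and~\ref{thm:main}. To cover a point $x$ of a simplex we place the origin at the vertex where $x$ has its largest barycentric coordinate, and proceed in two stages:
\begin{itemize}
\item We project away all the coordinates of $x$ that exceed one. The image of $x$ is covered by Corollary~\ref{coro:corner}.
\item We restore those coordinates one at a time with Lemma~\ref{lemma:chimney}, making sure that no vertex crosses the facet opposite to the origin.
\end{itemize}

\subsection{Lifting along long fibers}

\begin{lemma}
\label{lemma:chimney}
Let $x\in\R^{k+1}$, and suppose that $x^{(k)}=\sum\lambda_iv_i$ is a convex combination of the vertices $v_0,\dots,v_k$ of a unimodular simplex for $\cL_k$. Let $a_0,\dots,a_k\ge1$ be real numbers with
\[
1\le x_{k+1}\le\sum\lambda_ia_i-1 .
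\]
Then $x$ lies in a unimodular simplex for $\cL_{k+1}$ with all its vertices in the segments $\{v_i\}\times[0,a_i]$.
\end{lemma}

We allow $k=0$, in which case the given simplex is a point.

\begin{proof}
Since $a_i\ge1$, the $i$-th segment contains the lowest lift $\tilde v_i=(v_i,h_i)$. Let $(v_i,h_i+n_i\delta)$ be its highest lattice point. We have $h_i<1$ and $h_i+n_i\delta>a_i-1$. Therefore
\[
x=\sum\lambda_i\tilde v_i+t\,\delta e_{k+1}
\qquad\text{with}\quad 0<t<\sum\lambda_in_i .
\]
Apply Lemma~\ref{lemma:split} in the lattice $\cL_{k+1}\times\Z$, with $u=(\delta e_{k+1},0)$ and $b_i=(\tilde v_i,1)$. It gives a basis whose vectors have last coordinate one and whose convex hull contains $(x,1)$. Dropping the last coordinate yields the required simplex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simplex}]
Let $S$ be the simplex and let $x\in S$. Place the origin at a vertex where the barycentric coordinate of $x$ is at least $1/(d+1)$, and take the primitive edge vectors there as coordinate vectors. The lattice becomes some $\cL\supset\Z^d$. If $\ell_1,\dots,\ell_d\ge2d$ are the lengths of these edges, then
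\[
S=\{v\in\R^d_{\ge0}:f(v)\le1\},
\qquad\text{where}\quad f(v):=\sum_j\frac{v_j}{\ell_j},
\]
and $f(x)\le1-\frac1{d+1}$. We use the same formula for $f$ on each $\R^k$.

Order the coordinates so that $x_1,\dots,x_r\le1$ and $x_{r+1},\dots,x_d>1$, and put
\[
M_k:=\max\left\{\frac{r+k}{2d},\ f(x^{(k)})+\frac1{2d}\right\},
\qquad k=r,\dots,d .
\]
We claim that $x^{(k)}$ lies in a unimodular simplex contained in $\{v\in\R^k_{\ge0}:f(v)\le M_k\}$. Since $M_d\le1$, the case $k=d$ proves the theorem.

For $k=r$ the claim is trivial if $r=0$. Otherwise it follows from Corollary~\ref{coro:corner} applied to $\cL_r$, because $f(v)\le|v|/(2d)$.

Assume the claim for some $k<d$, with vertices $v_i$ and barycentric coordinates $\lambda_i$. Let
\[
a_i:=\ell_{k+1}\bigl(M_{k+1}-f(v_i)\bigr),
\]
so that $f\le M_{k+1}$ on $\{v_i\}\times[0,a_i]$. When $k$ increases by one, both terms in the definition of $M_k$ increase by at least $1/\ell_{k+1}$. Hence $a_i\ge1$. Also,
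\[
\sum\lambda_ia_i=\ell_{k+1}\bigl(M_{k+1}-f(x^{(k)})\bigr)
\ge x_{k+1}+\frac{\ell_{k+1}}{2d}\ge x_{k+1}+1 .
\]
Lemma~\ref{lemma:chimney} now gives the claim for $k+1$.
\end{proof}

\subsection{The two constants}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound for cones is Theorem~\ref{thm:cone}. For polytopes, triangulate $P$ into lattice simplices. If $c\ge2d$, Theorem~\ref{thm:simplex} applies to the $c$-th dilation of each of them.

The lower bounds come from a standard example (compare~\cite{EW}), which we include for completeness. For an integer $q\ge d$ let
\[
\cL:=\Z^d+\Z\cdot\tfrac1q(1,-1,\dots,-1).
\]
The vectors $e_j$ are primitive in $\cL$. Consider a finite cover of $\R^d_{\ge0}$ by unimodular cones, or of $c\conv(0,e_1,\dots,e_d)$ by unimodular simplices. Some member of the cover has a facet in the hyperplane $\{x_1=0\}$. By unimodularity its remaining generator, or vertex, $v$ has $v_1=1/q$. Then $v_j\ge1-1/q$ for all $j\ge2$, so
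\[
|v|\ge d-1-\frac{d-2}q>d-2 .
\]
This gives $\cpol_d\ge d-1$ and, letting $q\to\infty$, also $\ccone_d\ge d-1$.
\end{proof}

\section{Unimodular covers of other polytopes with long edges}
\label{sec:edges}

\subsection{$P$ is a zonotope}

The argument is that of Section~\ref{sec:simplices}, with Proposition~\ref{prop:cube} in place of Corollary~\ref{coro:corner}.

\begin{proof}[Proof of Theorem~\ref{thm:edges}(1)]
Up to a lattice translation, $P$ is the Minkowski sum of one edge from each parallel class. It is tiled by lattice translates of the parallelepipeds spanned by $d$ linearly independent ones among these edges~\cite{She}. So we may assume that $P=\prod_j[0,\ell_j]$, with integers $\ell_j\ge8$ and a lattice $\cL\supset\Z^d$.

Let $x\in P$. By choosing the vertex that serves as the origin we can assume $x_j\le\ell_j/2$ for all $j$. Order the coordinates so that exactly the first $r$ of them are at most one. By Proposition~\ref{prop:cube} (or trivially, if $r=0$), $x^{(r)}$ lies in a unimodular simplex contained in $\prod_{j\le r}[0,\ell_j]$. For $k=r,\dots,d-1$ we have $1<x_{k+1}\le\ell_{k+1}-1$. So Lemma~\ref{lemma:chimney}, with all $a_i=\ell_{k+1}$, restores the remaining coordinates one by one.
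\end{proof}

\subsection{$P$ is arbitrary}

We cover $P$ with $2d$-th dilations of lattice polytopes. For this we need to know that a polytope with long edges, shrunk slightly towards a lattice vertex, fits inside its own integer hull. The other vertices need not be lattice points.

\begin{lemma}
\label{lemma:hull}
Let $\ell>d$ and let $Q\subset\R^d$ be a polytope with a vertex at the origin. Suppose that each edge vector of $Q$ has the form $tu$, with $u\in\Z^d$ and $t\ge\ell$ real. Then
\[
\left(1-\frac d\ell\right)Q\subset\conv(Q\cap\Z^d).
\]
\end{lemma}

\begin{proof}
Let $\varphi$ be a linear functional and let $M\ge0$ be its maximum on $Q$. It is enough to find a lattice point of $Q$ where $\varphi\ge(1-d/\ell)M$. If $M=0$ we take the origin.

Otherwise, follow a path of edges along which $\varphi$ increases, from the origin to a vertex $w$ with $\varphi(w)=M$. Let $E$ be the linear span of the path and $s:=\dim E$. Choose $s$ edges $[a_i,a_i+t_iu_i]$ of the path, with $t_i\ge\ell$, whose directions $u_i\in\Z^d$ are a basis of $E$. Consider
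\[
B:=\left(1-\frac s\ell\right)w+\frac1\ell\sum_{i=1}^s[a_i,a_i+\ell u_i].
\]
Each point of $B$ is a convex combination of $w$ and points of the path. So $B\subset Q$, and $\varphi\ge(1-s/\ell)M$ on $B$. On the other hand, $B$ is a translate of $\sum_i[0,u_i]$ by a vector of $E$. Hence it contains a point of $\sum_i\Z u_i\subset\Z^d$.
\end{proof}

The last step uses the covering of $P$ by homothetic copies at its vertices, which also appears in~\cite{Gub}.

\begin{proof}[Proof of Theorem~\ref{thm:edges}(2)]
For each vertex $v$ of $P$ let $Q_v:=\frac1{2d}(P-v)$ and $H_v:=\conv(Q_v\cap\Z^d)$. Lemma~\ref{lemma:hull} applies to $Q_v$ with $\ell=d(d+1)$, and gives
\[
v+\frac d{d+1}(P-v)\ \subset\ v+2d\,H_v\ \subset\ P .
\]
In particular $H_v$ is a lattice $d$-polytope, so $v+2d\,H_v$ has a unimodular cover by Theorem~\ref{thm:main}.

Every point of $P$ is a convex combination of at most $d+1$ vertices, one of which has coefficient at least $1/(d+1)$. Thus the polytopes on the left cover $P$.
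\end{proof}

\end{document}
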